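# Non-linear solvable groups of type F_n that are residually p for every prime p

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n$ we construct a solvable group of derived length 3 and type $F_n$ that is residually torsion-free nilpotent, and hence residually $p$ for every prime $p$, but is not linear over any commutative ring. Its Dehn function, its depth function and the complexity of its word problem can be made to exceed any given computable function. The derived length cannot be lowered, and $F_n$ cannot be replaced by $F_\infty$. The construction also gives torsion-free solvable groups of derived length 3 and type $F_n$ with unsolvable word problem.

## 1. Introduction

A group has *type $F_n$* if it has a classifying space with finite $n$-skeleton. Thus $F_1$ means finitely generated and $F_2$ means finitely presented. The *depth function* of a finitely generated residually finite group assigns to $\ell$ the least $k$ such that every nontrivial element of length at most $\ell$ survives in a quotient of order at most $k$.

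### Previous results

Lee [Le] constructed finitely generated solvable groups of derived length 4 that are residually 2 and are not linear over any field. Finitely generated examples also follow from classical results. Non-cyclic free solvable groups of derived length 3 are residually $p$ by Gruenberg [Gr], and they are non-linear by Mal'cev's theorem that solvable linear groups are virtually nilpotent-by-abelian. Robinson and Strebel [RS] found finitely presented solvable groups that are non-linear for the same reason.

The strongest previous result I know in this direction is due to Kharlampovich, Myasnikov and Sapir [KMS]. It builds on Kharlampovich's finitely presented solvable group with unsolvable word problem [Kh]. They construct finitely presented, residually finite, solvable groups of derived length 3 with arbitrarily hard word problem and arbitrarily large Dehn and depth functions. Their groups are extensions of an infinite elementary abelian group by a metabelian group. So they have torsion, and each can be residually $p$ for at most one prime.

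Among more recent work, Darbinyan [Da] realizes all sufficiently fast depth functions by finitely generated solvable groups of derived length 3, without finite presentability. Bartholdi and Mikhailov [BM] construct a group of type $F_n$ containing every recursively presented group. Such a group is neither solvable nor residually finite.

### New results

**Theorem A.** *Let $n\ge2$ and let $f:\mathbb N\to\mathbb N$ be computable. There is a group $G$ with the following properties.*

1. *$G$ is solvable of derived length 3 and has type $F_n$.*
2. *$G$ is residually torsion-free nilpotent. In particular, it is torsion-free and is residually a finite $p$-group for every prime $p$.*
3. *$G$ does not embed in $\mathrm{GL}_m(A)$ for any $m$ and any commutative ring $A$.*
4. *For every finite presentation of $G$, the Dehn function, the depth function, and the worst-case running time of each algorithm solving the word problem all exceed $f(\ell)$ for all sufficiently large $\ell$.*

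**Theorem B.** *For every $n\ge 2$ there are torsion-free solvable groups $G$ and $\widetilde G$ of derived length 3 and type $F_n$ such that:*

1. *$G$ has unsolvable word problem;*
2. *$\widetilde G$ is linear in characteristic 0, is residually torsion-free nilpotent, and has unsolvable conjugacy problem.*

Theorem A improves Lee's theorem in the finiteness property, the derived length, the set of primes and the class of coefficient rings. It improves the existence theorem quoted from [KMS] from $F_2$ to $F_n$, and from residual finiteness to residual torsion-free nilpotence. To my knowledge, it is new already for $n=2$. Theorem B(1) extends Kharlampovich's theorem from $F_2$ to every $F_n$ at the same derived length.

Theorem A is sharp in four respects.

* The derived length cannot be 2. Finitely generated metabelian groups are linear over finite products of fields [We].
* $F_n$ cannot be replaced by $F_\infty$. Solvable groups of type $F_\infty$ are constructible [Kr], and hence linear over $\mathbb Q$ [LR, §11.2].
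* Commutativity of $A$ is needed. A residually torsion-free nilpotent group is bi-orderable, so it embeds in the multiplicative group of a Mal'cev–Neumann division ring.
* Computability of $f$ is needed. A finitely presented residually finite group has solvable word problem and computable Dehn and depth functions.

### Method

Sections 3–5 build solvable groups of type $F_n$ from polynomials of degree at most one in each variable. For two variables, the basic group is a version of Abels' group [Ab]. The usual higher analogues of Abels' group [AB] have unbounded derived length, whereas ours have derived length 3.

Section 6 encodes a counter machine in a central subgroup. The idea of simulating counter machines in solvable groups comes from [Kh]. The use of machines that halt from every configuration comes from [KMS]. Our residual property is proved using power series in a variable that records time.

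Throughout, $n\ge2$ is fixed, $\mathbb N$ contains $0$, and $[g,h]=ghg^{-1}h^{-1}$.

## 2. Tools for finiteness properties

We use three standard facts.

* **Extensions** [Ge, §7.2]. An extension of a group of type $F_n$ by a group of type $F_n$ has type $F_n$.
* **Brown's criterion** [Br, Propositions 1.1 and 3.1]. Suppose a group acts on an $(n-1)$-connected CW complex, permuting the cells with finitely many orbits. If all cell stabilizers have type $F_n$, then so does the group.
* **The Morse lemma** [BB, Lemma 2.5]. Let $\varphi$ be a real function on a contractible affine cell complex that is affine on cells, is nonconstant on edges, and takes integer values on vertices. If all ascending and descending links are $(n-1)$-connected, then the level sets of $\varphi$ are $(n-1)$-connected.

We also need a criterion for passing to quotients.

**Lemma 2.1.** *Let $\Gamma\to G$ be a surjective homomorphism. Suppose that for every $m\ge1$ the $m$-fold fibre product $\Gamma^{[m]}=\Gamma\times_G\dots\times_G\Gamma$ has type $F_n$. Then $G$ has type $F_n$.*

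*Proof.* Call a space *$n$-finite* if it is homotopy equivalent to a CW complex with finite $n$-skeleton. A double mapping cylinder of $n$-finite spaces is $n$-finite.

Let $Y$ be the quotient of a contractible free $\Gamma$-complex by $\ker(\Gamma\to G)$. Then $G$ acts freely on $Y$. The space $Y^m/G$ is a classifying space for $\Gamma^{[m]}$, so it is $n$-finite.

Let $J_k$ be the join of $k$ copies of $Y$. For $l\geq0$, the space $(J_{k+1}\times Y^l)/G$ is the double mapping cylinder of
$$(J_k\times Y^l)/G\longleftarrow (J_k\times Y^{l+1})/G\longrightarrow Y^{l+1}/G .$$
By induction on $k$, all the spaces $(J_k\times Y^l)/G$ are $n$-finite. In particular, $J_{n+1}/G$ is $n$-finite. Its universal cover $J_{n+1}$ is $(n-1)$-connected. Attaching cells of dimension greater than $n$ therefore gives a classifying space for $G$. ∎

## 3. The coefficient rings

Define polynomials $p_1,\dots,p_n\in\mathbb Z[z]$ by
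$$p_1=1+z,\qquad p_{i+1}=1+z\,p_1\cdots p_i .$$
They are monic, have nonnegative coefficients and constant term 1, and any two of them generate the unit ideal.

For a finite set $D$ of variables, put
$$R_D=\mathbb Z[\,z,\ p_i(z)^{-1}: z\in D,\ 1\le i\le n\,]=\bigotimes_{z\in D}R_{\{z\}} .$$
Since $p_i(0)=1$, this is a subring of the power series ring $\mathbb Z[[D]]$. Let $Q_D\le R_D^\times$ be the free abelian group with basis the $p_i(z)$. Let $\mathrm{Aff}_D=R_D\rtimes Q_D$ be the group of maps $x\mapsto\lambda x+a$ with $\lambda\in Q_D$ and $a\in R_D$.

Inverting polynomials to improve finiteness properties is an idea of Baumslag [Ba]. Results similar to the next lemma appear in [KM], and the method of level sets in products of trees is used in [Bu].

**Lemma 3.1.** *For every $D$ and every $m\ge0$, the group $R_D^m\rtimes Q_D$, with $Q_D$ acting by scalars, has type $F_n$.*

*Proof.* We induct on $|D|$. For $D=\emptyset$ the group is $\mathbb Z^m$. Otherwise write $D=D'\sqcup\{z\}$, $\Lambda=R_{\{z\}}$ and $B=R_{D'}^m$. The group is
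$$\Gamma=(B\otimes\Lambda)\rtimes(Q_{D'}\times Q_{\{z\}}).$$

For $h\in\mathbb Z$, define subgroups of $\Lambda$ by
$$\Lambda_0(h)=\{g:\deg g<h\},\qquad \Lambda_i(h)=p_i^{-h}\,\mathbb Z[z,\,p_j^{-1}:j\ne i]\quad(1\le i\le n).$$
Here $\deg$ is the degree of the numerator minus that of the denominator. For each $i$, these subgroups increase with $h$ and exhaust $\Lambda$.

Let $\mathcal T_i$ be the graph with vertices $(h,u)$, where $u\in B\otimes(\Lambda/\Lambda_i(h))$, and with an edge from $(h,u)$ to $(h+1,\bar u)$, where $\bar u$ is the image of $u$. Each vertex has exactly one higher neighbour and at least one lower neighbour. Any two upward rays merge. Thus $\mathcal T_i$ is a tree.

Put $d_0=1$ and $d_j=\deg p_j$. Multiplication by $p_j$ maps $\Lambda_j(h)$ onto $\Lambda_j(h-1)$, maps $\Lambda_0(h)$ onto $\Lambda_0(h+d_j)$, and preserves the other $\Lambda_i(h)$. Hence $\Gamma$ acts on the cube complex $\mathcal T_0\times\dots\times\mathcal T_n$, preserving the function $\varphi=\sum_i d_ih_i$.

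The ascending links of $\varphi$ are simplices. The descending links are joins of $n+1$ nonempty sets, so they are $(n-1)$-connected. By the Morse lemma, the level set $\varphi^{-1}(d)$, where $d=\sum_i d_i$, is $(n-1)$-connected.

A cube is determined by its lowest vertex and its set of coordinate directions, and it has the same stabilizer as that vertex. If the cube meets $\varphi^{-1}(d)$, then $\varphi$ has a value $k\in\{0,\dots,d\}$ at that vertex. Using $Q_{\{z\}}$, we can move the vertex to one with heights $(k,0,\dots,0)$.

The $p_i$ are monic and pairwise comaximal, so partial fractions give
$$\Lambda=\mathbb Z[z]\oplus P_1\oplus\dots\oplus P_n,$$
where $P_i$ consists of the proper fractions whose denominator is a power of $p_i$. It follows that
$$\Lambda\longrightarrow \Lambda/\Lambda_0(k)\oplus\bigoplus_{i\ge1}\Lambda/\Lambda_i(0)\cong z^k\mathbb Z[z]\oplus P_1\oplus\dots\oplus P_n$$
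is split surjective with kernel $\mathbb Z^k$.

Thus $B\otimes\Lambda$ is transitive on the vertices with heights $(k,0,\dots,0)$. Their stabilizers in $\Gamma$ are isomorphic to $B^k\rtimes Q_{D'}$, which has type $F_n$ by induction. Brown's criterion now applies to the action on $\varphi^{-1}(d)$. ∎

## 4. Multi-affine polynomials

Let $R$ be a nonzero commutative ring and $N$ an $R$-module. Write $N\langle x_1,\dots,x_k\rangle$ for the module of *multi-affine* polynomials. These are the polynomials in commuting variables, with coefficients in $N$, of degree at most one in each variable.

Define a poset $X_k(N)$ as follows. Its elements are the pairs $(a,P)$, where $a\in(R\sqcup\{*\})^k$ and $P\in N\langle x_i:a_i=*\rangle$. We put $(a,P)\ge(a',P')$ if $a'$ is obtained from $a$ by replacing some stars with elements of $R$, and $P'$ is obtained by substituting those elements in $P$. This construction is functorial in $N$. We identify posets with their order complexes.

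**Lemma 4.1.** *$X_k(N)$ is $(k-1)$-connected.*

*Proof.* We induct on $k$, for all $N$ simultaneously. The space $X_0(N)=N$ is nonempty, so assume $k\ge1$. Put $X=X_k(N)$ and $N'=N\langle x_k\rangle$.

The elements of $X$ with last coordinate $*$ form a copy $B$ of $X_{k-1}(N')$. For $c\in R$, let $C_c$ be the subposet of elements with last coordinate $*$ or $c$. Then $X$ is the union of the complexes $C_c$, and any two of them intersect in $B$.

Substituting $x_k=c$ is an order-preserving retraction of $C_c$ that sends every element to one below or equal to it. It therefore gives a homotopy equivalence $C_c\to X_{k-1}(N)$. Under this equivalence, the inclusion $B\to C_c$ becomes the map induced by evaluation $\mathrm{ev}_c:N'\to N$.

By induction, $B$ and $C_c$ are $(k-2)$-connected. Since $\mathrm{ev}_c$ has an $R$-linear section, $B\to C_c$ is surjective on $\pi_{k-1}$. Hence the pair $(C_c,B)$ is $(k-1)$-connected. Up to homotopy equivalence relative to $B$, the space $C_c$ is thus obtained from $B$ by attaching cells of dimension at least $k$. Consequently $\pi_j(C_0)\to\pi_j(X)$ is surjective for $j\le k-1$.

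It remains to show that $C_0\to X$ is null-homotopic. The linear map $v\mapsto(1-x_k)v$ from $N$ to $N'$ induces a map $\sigma:X_{k-1}(N)\to B$.

* Evaluating at $0$ gives the identity of $N$. So $\sigma$ is a homotopy equivalence as a map into $C_0$.
* Evaluating at $1$ gives zero. So, as a map into $C_1$, $\sigma$ factors up to homotopy through $X_{k-1}(0)$. That poset has a greatest element and is contractible.

Thus $\sigma$ is null-homotopic in $X$, and so is the inclusion of $C_0$. ∎

For $R=R_D$, the group $\mathrm{Aff}_D^k$ acts on $N\langle x_1,\dots,x_k\rangle$ by $gP=P\circ g^{-1}$. Its elements act as the substitutions $x_i\mapsto\lambda_ix_i+a_i$.

**Proposition 4.2.** *If $N$ is a finitely generated free $R_D$-module, then $N\langle x_1,\dots,x_n\rangle\rtimes\mathrm{Aff}_D^n$ has type $F_n$.*

*Proof.* The group acts on $X_n(N)$. A polynomial $P'$ acts by $(a,P)\mapsto(a,P+P'|_a)$. An element $g\in\mathrm{Aff}_D^n$ acts by $(a,P)\mapsto(ga,P\circ g^{-1})$, with stars left fixed.

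Consider a simplex $(a^0,P_0)>\dots>(a^l,P_l)$. Using $\mathrm{Aff}_D^n$, we can make all non-star entries of $a^l$ zero. Subtracting $P_0$ then makes all the $P_j$ zero. So there are finitely many orbits of simplices.

Let $I\subseteq J$ be the sets of non-star positions of $a^0$ and $a^l$. The stabilizer of the normalized simplex is the case $k=n$ of
$$\Gamma(k,I,J)=M_I\rtimes\Big(\prod_{j\in J}Q_D\times\prod_{j\notin J}\mathrm{Aff}_D\Big).$$
Here $M_I\le N\langle x_1,\dots,x_k\rangle$ consists of the polynomials that vanish when all the $x_i$ with $i\in I$ are set to zero.

We show by induction on $|I|$ that every $\Gamma(k,I,J)$ has type $F_n$. If $I=\emptyset$, then $M_I=0$ and Lemma 3.1 applies. Otherwise choose $i\in I$. Setting $x_i=0$ and forgetting the $i$-th factor gives a surjection onto $\Gamma(k-1,I\setminus\{i\},J\setminus\{i\})$, after renumbering. Its kernel is
$$x_i\,N\langle x_j:j\ne i\rangle\rtimes Q_D,$$
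where $\lambda\in Q_D$ acts by the scalar $\lambda^{-1}$. This kernel has type $F_n$ by Lemma 3.1, which completes the induction.

Lemma 4.1 and Brown's criterion finish the proof. ∎

## 5. The groups

Let $D\neq\emptyset$, and let $N\ne0$ be a finitely generated free $R_D$-module. Let $\Theta$ be a finite set. For each $\theta\in\Theta$, suppose we are given a subset $D_\theta\subseteq D$ and an element $r_\theta\in N$. Assume that
$$\bigoplus_{\theta}R_{D_\theta}\to N,\qquad (u_\theta)\mapsto\sum_\theta u_\theta r_\theta,\qquad\text{is injective.}\tag{I}$$
Put $L_\theta=R_{D_\theta}r_\theta$ and $L=\bigoplus_\theta L_\theta$. These are additive subgroups of $N$, but usually not $R_D$-submodules.

Take disjoint blocks of $n$ new variables each: one block $\mathbf x^0$, and one block $\mathbf x^\theta$ for each $\theta$. Let $M$ be the module of multi-affine polynomials in all these variables with coefficients in $N$. The group
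$$H=H_0\times\prod_\theta H_\theta,\qquad H_0=\mathrm{Aff}_D^n,\quad H_\theta=\mathrm{Aff}_{D_\theta}^n,$$
acts faithfully on $M$, each factor acting on its own block.

Put $K_\theta=L_\theta\langle\mathbf x^\theta\rangle\le M$. This subgroup is invariant under $H_\theta$, and the other factors of $H$ fix it pointwise. By (I), the sum $K=\sum_\theta K_\theta$ is direct. A polynomial lies in $K$ exactly when:

* its constant term lies in $L$;
* for each $\theta$, the coefficient of each nonconstant monomial in the block $\mathbf x^\theta$ alone lies in $L_\theta$;
* all its other coefficients vanish.

Define
$$\widetilde G=M\rtimes H,\qquad G=(M/K)\rtimes H .$$
The constant polynomials give a central subgroup $N/L$ of $G$.

Let $\mathfrak m\subset R_D$ be the ideal generated by $D$. Call an additive subgroup $L'\le N$ *closed* if, for each $v\in N\setminus L'$, there are an integer $t$ and an additive map $N\to\mathbb Z$ that vanishes on $L'+\mathfrak m^tN$ but not on $v$. Taking power series coefficients shows that the zero subgroup is closed.

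**Proposition 5.1.**

1. *$\widetilde G$ and $G$ are solvable of derived length 3 and have type $F_n$.*
2. *$\widetilde G$ is linear in characteristic 0 and is residually torsion-free nilpotent.*
3. *If $L$ and all the $L_\theta$ are closed, then $G$ is residually torsion-free nilpotent.*
4. *If $N/L$ and all the $N/L_\theta$ are torsion-free, then so is $G$.*

*Proof.* (1) The $m$-fold fibre product of $\widetilde G$ over $G$ is isomorphic to $(M\oplus K^{m-1})\rtimes H$. Since $H_0$ acts trivially on $K$, there is an exact sequence
$$1\to M\rtimes H_0\to (M\oplus K^{m-1})\rtimes H\to\prod_\theta\big(K_\theta^{m-1}\rtimes H_\theta\big)\to1 .$$
We have $M=N'\langle\mathbf x^0\rangle$ for a finitely generated free $R_D$-module $N'$. We also have $K_\theta^{m-1}\cong R_{D_\theta}^{m-1}\langle\mathbf x^\theta\rangle$. By Proposition 4.2, the kernel and the quotient have type $F_n$. Hence all the fibre products, including $\widetilde G$, have type $F_n$. By Lemma 2.1, so does $G$.

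Both groups are abelian-by-metabelian, so it remains to show that $G$ is not metabelian. Choose $z\in D$, a basis vector $e$ of $N$, and two variables $x,x'$ in $\mathbf x^0$. The commutator of the substitution $x\mapsto(1+z)x$ with $xx'e$ is $zxx'e$. The derived subgroup also contains a substitution $x\mapsto x+a$ with $a\ne0$. The commutator of these two elements is $\pm azx'e$, which is not in $K$.

(2) and (3). The group $\widetilde G$ acts faithfully by affine maps on the finitely generated free $R_D$-module $M$. Hence it is linear over the fraction field of $R_D$.

The ring $R_D/\mathfrak m^t$ is isomorphic to $\mathbb Z[D]/(D)^t$, so $M/\mathfrak m^tM$ is a finitely generated abelian group. Filter it by powers of $\mathfrak m$, and refine this filtration by total degree in the $x$-variables. Since $Q_D\subset1+\mathfrak m$, the group $H$ acts trivially on every factor of the resulting finite filtration.

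Let $K'$ be $0$ or $K$, and let $M_t$ be the quotient of $M/(K'+\mathfrak m^tM)$ by its torsion subgroup. The affine action of $(M/K')\rtimes H$ on $M_t$ is unitriangular over $\mathbb Q$. Its image is therefore torsion-free nilpotent.

For $K'=0$, the maps $M\to M_t$ are jointly injective, so these actions are jointly faithful. This proves (2). It also shows that $H$ is residually torsion-free nilpotent.

For $K'=K$, the closedness hypotheses and the coefficientwise description of $K$ show that each nonzero element of $M/K$ survives in some $M_t$. It acts there as a nontrivial translation. Every element of $G$ outside $M/K$ survives in $H$. This proves (3).

(4) The group $M/K$ is a direct sum of copies of $N$, $N/L$ and the $N/L_\theta$. The group $H$ is torsion-free. ∎

## 6. Counter machines

A *machine* has a finite set $S$ of states, a finite set $E$ of counters, and a finite set $\Theta$ of commands. A *configuration* is an element of $S\times\mathbb N^E$.

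A command $\theta$ consists of $q\in S$, $q'\in S\sqcup\{\mathrm{acc}\}$, vectors $\alpha,\beta\in\mathbb N^E$, and a subset $E_\theta\subseteq E$. It performs the moves
$$(q,\alpha+\gamma)\to(q',\beta+\gamma)\qquad(\gamma\in\mathbb N^{E_\theta}\subseteq\mathbb N^E).$$
This includes the usual increments, decrements and zero tests. We always require the domains of the commands to be pairwise disjoint, so machines are deterministic.

A configuration is *stuck* if no command applies to it. It is *accepted* if its run reaches $\mathrm{acc}$, and the number of steps is then its *acceptance time*. A machine is *reversible* if the ranges of its commands are pairwise disjoint. It is *mortal* if no configuration has an infinite run.

Regard $E$ as a set of variables, and put $V=R_E^S\subset\mathbb Z[[E]]^S$, with basis $(e_q)_{q\in S}$. Identify the configuration $(q,\gamma)$ with the monomial $z^\gamma e_q$. Every element of $V$ is then a possibly infinite integer combination of configurations, and so has a support.

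Call a machine *tight* if it is reversible, is mortal, and satisfies:

> $(*)$ If all configurations in the support of some $v\in V$ are accepted, then their acceptance times are bounded.

Deleting commands from a tight machine leaves a tight machine.

### 6.1. The relations of a machine

Let $w$ be a new variable. Put $D=E\sqcup\{w\}$ and $N=R_D^S$. For a command $\theta$ as above, put
$$D_\theta=E_\theta\sqcup\{w\},\qquad r_\theta=z^\alpha e_q-w\,z^\beta e_{q'},\qquad\text{where } e_{\mathrm{acc}}=0 .$$
As before, let $L_\theta=R_{D_\theta}r_\theta$ and $L=\sum_\theta L_\theta$.

**Proposition 6.1.** *For every machine:*

1. *condition (I) holds;*
2. *a configuration lies in $L$ if and only if it is accepted;*
3. *$N/L$ and all the $N/L_\theta$ are torsion-free;*
4. *if the machine is tight, then $L$ and all the $L_\theta$ are closed.*

*Proof.* The assertions about $L_\theta$ follow from those about $L$ by deleting all other commands.

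In one variable we have
$$R_{\{z\}}=\mathbb Z\oplus\mathbb Zz\oplus\dots\oplus\mathbb Zz^{k-1}\oplus z^kR_{\{z\}}$$
for every $k$. Taking tensor products shows that restricting a series to the domain of $\theta$ is a projection of $V$ onto $V_\theta=R_{E_\theta}z^\alpha e_q$. Since the domains are disjoint,
$$V=V_0\oplus\bigoplus_\theta V_\theta,$$
where $V_0$ consists of the elements supported on stuck configurations.

Let $\pi:V\to V_0$ be the projection. Define $T:V\to V$ to be zero on $V_0$, and on $V_\theta$ by
$$T(uz^\alpha e_q)=uz^\beta e_{q'}\qquad(u\in R_{E_\theta}).$$
So $T$ advances each configuration by one step, discarding those that are stuck or that move to $\mathrm{acc}$.

We have $V[w]\subseteq N=V\otimes R_{\{w\}}\subseteq V[[w]]$. Extend $T$ and $\pi$ coefficientwise to $V[[w]]$. Both extensions preserve $N$. By the definition of $r_\theta$,
$$\sum_\theta u_\theta r_\theta=(1-wT)\sum_\theta u_\theta z^{\alpha_\theta}e_{q_\theta},
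\qquad\text{and so}\qquad L=(1-wT)(N\cap\ker\pi).$$
The operator $1-wT$ is invertible on $V[[w]]$, with inverse $\sum_jw^jT^j$. This proves (1).

For $u\in V$, we have $u-\pi u-wTu=(1-wT)(u-\pi u)\in L$. Since $L$ is an $R_{\{w\}}$-module, iterating gives
$$u\equiv\sum_{j<t}w^j\pi T^ju+w^tT^tu\pmod L.\tag{6.1}$$
Note also that any element of $N$ can be multiplied into $V[w]$ by a product of the $p_i(w)$, and that this does not affect membership in $L$.

(2) An accepted configuration lies in $L$ by (6.1). Conversely, suppose that a configuration $c$ lies in $L$. Then $g(w)c=(1-wT)u$ for some product $g$ of the $p_i$ and some $u\in V[w]$ with $\pi u=0$. Thus
$$u=g(w)\sum_j w^jT^jc .$$
Each $T^jc$ is a configuration or zero, and $g$ has nonnegative coefficients, so no cancellation occurs. Since $u$ is a polynomial in $w$, the run of $c$ is finite. Since $\pi u=0$, it contains no stuck configuration. Hence $c$ is accepted.

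(3) Suppose that $kv=(1-wT)u$, where $k\geq1$, $u,v\in N$ and $\pi u=0$. We may assume that $u,v\in V[w]$. Since $u=k(1-wT)^{-1}v$, every coefficient of $u$ lies in $kV$. So $u=ku'$ with $u'\in V[w]\cap\ker\pi$, and $v=(1-wT)u'\in L$.

(4) Consider the $R_{\{w\}}$-linear map
$$\Phi=\pi(1-wT)^{-1}:N\to V_0[[w]].$$
It vanishes on $L$. For a stuck configuration $c$, the coefficient of $w^tc$ in $\Phi(v)$ is a fixed finite sum of power series coefficients of $v$. This coefficient is therefore an additive map $N\to\mathbb Z$ that vanishes on $L+\mathfrak m^sN$ for large $s$. So it suffices to prove that $\ker\Phi\subseteq L$.

Suppose that $\Phi(v)=0$. We may assume that $v\in V[w]$, of degree at most $t$. Applying (6.1) to each coefficient gives
$$v\equiv v'+w^tu\pmod L,$$
where $u\in V$, and $v'\in V_0[w]$ has degree less than $t$. Therefore
$$0=\Phi(v)=v'+w^t\sum_jw^j\pi T^ju .$$
It follows that $v'=0$ and that $\pi T^ju=0$ for all $j$.

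Suppose some configuration $c$ in the support of $u$ is not accepted. By mortality, it reaches a stuck configuration $c'$ after some number $j$ of steps. By reversibility, no other configuration reaches $c'$ in exactly $j$ steps. Hence $c'$ has a nonzero coefficient in $\pi T^ju$, a contradiction.

So $u$ is supported on accepted configurations. By $(*)$, some power of $T$ kills $u$. Now (6.1) gives $u\in L$, and hence $v\in L$. ∎

### 6.2. Existence of tight machines

**Proposition 6.2.** *For every computable set $\Omega\subseteq\mathbb N$ there is a tight machine, with a state $s$ and counters $y,y'$, such that the configuration $(yy')^me_s$ is accepted if and only if $m\in\Omega$.*

*Proof.* By the universality of register machines [Mi], there is a machine $\mathcal M_0$ with states $s,\mathrm{yes},\mathrm{no}$ such that the run from $(s;m,0,\dots,0)$ reaches $\mathrm{yes}$ if $m\in\Omega$ and reaches $\mathrm{no}$ otherwise. We may assume that no command enters $s$ or $\mathrm{acc}$, and that none leaves $\mathrm{yes}$ or $\mathrm{no}$.

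We modify this machine in three steps. The first is the standard recording of history, as in [Mo]. The second uses the idea of running forwards and backwards, as in [KO] and [KMS]. The third secures $(*)$. In the lists of commands, $i$ and $j$ range over $\mathbb N$.

**Step 1: reversibility.** Number the commands $\theta_0,\dots,\theta_{k-1}$. Add two counters. For each state $q\ne s$, add states $q_0,\dots,q_{k-1},q_*$. Let $\mathcal M_1$ have the following commands:
$$\begin{aligned}
(q,\gamma;i,0)&\to(q'_l,\gamma';i,0)&&\text{if $\theta_l$ sends $(q,\gamma)$ to $(q',\gamma')$},\\
(q_l,\gamma;i,j)&\to(q_{l-1},\gamma;i,j+1)&&(1\le l<k),\\
(q_0,\gamma;i+1,j)&\to(q_{k-1},\gamma;i,j+1),\\
(q_0,\gamma;0,j)&\to(q_*,\gamma;0,j),\\
(q_*,\gamma;i,j+1)&\to(q_*,\gamma;i+1,j),\\
(q_*,\gamma;i,0)&\to(q,\gamma;i,0).
\end{aligned}$$

The domains are disjoint. At most two commands enter $q_l$, and their ranges are distinguished by whether the last counter is zero. The two commands entering $q_*$ are distinguished in the same way by the other new counter. At most one command enters an old state. So $\mathcal M_1$ is reversible.

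A move by $\theta_l$ is simulated by a run from $(q,\gamma;i,0)$ to $(q',\gamma';ki+l,0)$. Thus, from its input configuration $c_m=(s;m,0,\dots,0)$, the machine $\mathcal M_1$ reaches $\mathrm{yes}$ or $\mathrm{no}$ according to whether $m\in\Omega$.

**Step 2: mortality.** Take two copies $q^\pm$ of each state of $\mathcal M_1$, and write $c^\pm$ for the two copies of a configuration $c$. Add two further counters. Let $\mathcal M_2$ have the following commands:
$$\begin{aligned}
(c^+;i+1,j)&\to(c'^+;i,j+1)&&\text{if $c\to c'$ in $\mathcal M_1$},\\
(c^+;0,j)&\to(c^-;0,j)&&\text{if the state of $c$ is not yes or no},\\
(c'^-;i,j+1)&\to(c^-;i+1,j)&&\text{if $c\to c'$ in $\mathcal M_1$},\\
(c_m^-;i,0)&\to(c_m^+;i+1,0)&&(m\in\mathbb N).
\end{aligned}$$

Each line consists of finitely many commands. Within a line, domains are disjoint and ranges are disjoint, because $\mathcal M_1$ is deterministic and reversible. Different lines are distinguished, in both domain and range, by the sign or by the vanishing of a new counter. Hence $\mathcal M_2$ is a reversible machine.

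Consider the run from $(c_m^+;i,0)$. If $\mathcal M_1$ halts from $c_m$ within $i$ steps, this run stops in the corresponding state $\mathrm{yes}^+$ or $\mathrm{no}^+$. Otherwise it makes $i$ steps forwards, undoes them, and reaches $(c_m^+;i+1,0)$. So it eventually stops, with the correct answer.

A run that never uses the fourth line is finite. A run that does use it passes through some $(c_m^+;i,0)$. Therefore $\mathcal M_2$ is mortal. No command leaves $\mathrm{yes}^+$ or $\mathrm{no}^+$.

**Step 3: doubling.** Suppose $\mathcal M_2$ has $d$ counters. The final machine has $3d$ counters, whose values we write as $(\xi,\eta,\zeta)\in(\mathbb N^d)^3$. Each command $\theta$ of $\mathcal M_2$ is replaced by the command
$$(q;\xi,\eta,0)\to(q';\xi',\eta',0),$$
which applies when $\theta$ sends $(q,\xi)$ to $(q',\xi')$ and also sends $(q,\eta)$ to $(q',\eta')$.

Add new states $u_1,\dots,u_d$. With $\varepsilon_l$ denoting the $l$-th unit vector, add the following commands:
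$$\begin{aligned}
(\mathrm{yes}^+;\xi,\eta,0)&\to(u_1;\xi,\eta,0),\\
(u_l;\xi+\varepsilon_l,\eta+\varepsilon_l,\zeta)&\to(u_l;\xi,\eta,\zeta+\varepsilon_l),\\
(u_l;\xi,\eta,\zeta)&\to(u_{l+1};\xi,\eta,\zeta)&&\text{if $l<d$ and $\xi_l=\eta_l=\zeta_{l+1}=0$},\\
(u_d;0,0,\zeta)&\to(\mathrm{acc};0,0,\zeta).
\end{aligned}$$

Projecting to $(q,\xi)$ shows that the doubled commands have disjoint domains, have disjoint ranges, and admit no infinite run. The new commands have disjoint domains. The two entering $u_l$ have ranges distinguished by whether $\zeta_l=0$. Each new loop decreases $\xi$. So the machine is reversible and mortal.

The configuration with state $s^+$, with $\xi=\eta=m\varepsilon_1$ and with $\zeta=0$ is accepted exactly when $m\in\Omega$. We take $s^+$ as the required state, and the first counters of the first two blocks as $y,y'$.

It remains to check $(*)$. Every command preserves $\xi-\eta$, so every accepted configuration has $\xi=\eta$. Suppose that $v\in V$ is supported on accepted configurations, and let $z$ be a counter in one of the first two blocks.

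Choose a nonzero $g\in\mathbb Z[z]$ such that $g(z)v$ is polynomial in $z$, say of degree at most $b$. If we fix the state and all the other counters, at most one value of $z$ gives an accepted configuration. The corresponding part of $v$ is therefore zero or a single term $az^j$. In the latter case $g(z)\,az^j$ has degree at most $b$, so $j\le b$. Hence $\xi$ and $\eta$ are bounded on the support of $v$.

Accepted configurations in the old states have $\zeta=0$, so only finitely many of them lie in the support. An accepted configuration in a state $u_l$ has acceptance time at most $\xi_1+\dots+\xi_d+d$. This proves $(*)$. ∎

## 7. Proofs of the theorems

Given a machine, form the groups $\widetilde G$ and $G$ of Section 5 from the data of Section 6.1. Fix a variable $x$ in the block $\mathbf x^0$. Let $\tau\in H_0$ be the substitution $x\mapsto x+1$. For a counter $y$, let $t_y\in H_0$ be the substitution $x\mapsto(1+y)x$. For every $v\in N$,
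$$[t_y,xv]=x\,yv,\qquad[\tau,xv]=v.\tag{7.1}$$
Thus we can effectively write any configuration, viewed as a constant polynomial, as a word in finitely many fixed group elements.

### Proof of Theorem B

Choose a machine whose set of accepted configurations is not computable [Mi]. By Propositions 5.1 and 6.1, the groups $G$ and $\widetilde G$ have the stated algebraic and finiteness properties.

A configuration is trivial in $G$ exactly when it lies in $L$, that is, when it is accepted. So the word problem of $G$ is unsolvable.

Choose one variable $x_\theta$ in each block $\mathbf x^\theta$, and put $P=\sum_\theta x_\theta r_\theta\in M$. The conjugates of $P$ in $\widetilde G$ are the polynomials
$$\sum_\theta(\lambda_\theta x_\theta+a_\theta)r_\theta\qquad(\lambda_\theta\in Q_{D_\theta},\ a_\theta\in R_{D_\theta}).$$
For a configuration $c$, it follows that $P+c$ is conjugate to $P$ exactly when $c\in L$. So the conjugacy problem of $\widetilde G$ is unsolvable. ∎

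### Proof of Theorem A

Define a word $W_m$ in four letters $a,b,c,d$ as follows. Start with $a$, apply $[b,\cdot\,]$ $m$ times, then apply $[c,\cdot\,]$ $m$ times, and finally apply $[d,\cdot\,]$ once. The length of $W_m$ is less than $6\cdot4^m$.

For a computable set $\Omega$, let $G_\Omega$ be the group $G$ associated with the machine of Proposition 6.2. By Propositions 5.1 and 6.1, it satisfies (1) and is residually torsion-free nilpotent. Finitely generated torsion-free nilpotent groups are residually $p$ for every prime $p$ [Gr], so $G_\Omega$ satisfies (2).

By (7.1), $W_m(xe_s,t_y,t_{y'},\tau)=(yy')^me_s$. Hence
$$W_m(xe_s,t_y,t_{y'},\tau)=1\text{ in }G_\Omega\iff m\in\Omega.\tag{7.2}$$
We now choose $\Omega$ so that (4) and (3) hold.

**Property (4).** We may assume that $f$ is nondecreasing and that $f(\ell)\ge2^\ell$. Put $\beta(j)=f(17^{j+1})$.

We use Rabin's theorem (see [Bl]): *for every computable $g$, there is a computable set $\Omega_0\subseteq\mathbb N$ such that every Turing machine deciding $\Omega_0$ takes more than $g(j)$ steps on all but finitely many inputs $j$.* Our Turing machines have a read-only input tape and several work tapes.

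Effectively number all triples consisting of a finite group presentation, four words in its generators, and a Turing machine. For the triple numbered $e$, define a procedure $\mathcal P_e$ as follows. On input $j$, substitute the four words into $W_{2j}$ and $W_{2j+1}$, obtaining words $U_j$ and $U'_j$. Then apply the first of these rules that gives an answer.

* Answer "yes" if $U_j$ has area at most $\beta(j)$, or if $U'_j$ survives in a quotient of order at most $\beta(j)$.
* Answer "no" if the same condition holds with $U_j$ and $U'_j$ interchanged.
* Run the Turing machine on $U_j$ for $\beta(j)$ steps. Answer "yes" if it declares $U_j$ trivial, and "no" if it declares $U_j$ nontrivial.

If no rule applies, stop without an answer.

All these tests are effective. For the area test, van Kampen's lemma bounds the lengths of the conjugators that need to be considered. So $\mathcal P_e$ is a Turing machine that always halts and can be constructed from $e$. Let $g(j)$ be one more than the largest running time of $\mathcal P_e$ on input $j$, over all $e\le j$. The function $g$ is computable.

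Choose $\Omega_0$ by Rabin's theorem, and put
$$\Omega=\{2j:j\in\Omega_0\}\cup\{2j+1:j\notin\Omega_0\},\qquad G=G_\Omega .$$

Take any finite presentation of $G$, words representing the four elements in (7.2), and any Turing machine solving the word problem for this presentation. Let $e$ be the number of this triple.

By (7.2), exactly one of $U_j$ and $U_j'$ is trivial, and it is $U_j$ precisely when $j\in\Omega_0$. Every answer of $\mathcal P_e$ therefore decides correctly whether $j\in\Omega_0$.

We can thus decide $\Omega_0$ by running $\mathcal P_e$ and, if it gives no answer, running a fixed decision procedure for $\Omega_0$. Whenever $j\ge e$ and $\mathcal P_e$ answers, this takes at most $g(j)$ steps. By the choice of $\Omega_0$, the procedure $\mathcal P_e$ answers for only finitely many $j$.

Consequently, for all large $j$:

* the trivial word among $U_j,U'_j$ has area greater than $\beta(j)$;
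* the nontrivial word dies in every quotient of order at most $\beta(j)$;
* the given algorithm takes more than $\beta(j)$ steps on $U_j$.

Both words have length $O(16^j)$, hence at most $17^j$ for large $j$. The three functions in (4), taken over words of length at most $\ell$, are nondecreasing. For $17^j\le\ell<17^{j+1}$ with $j$ large, each therefore exceeds $\beta(j)\ge f(\ell)$. This proves (4).

**Property (3).** By (4), the word problem of $G$ is not solvable in polynomial time. It suffices to show that every finitely generated subgroup of $\mathrm{GL}_m(A)$, with $A$ commutative, has word problem solvable in polynomial time.

Replace $A$ by the subring generated by the entries of the generators and their inverses. Write $A=\mathbb Z[z_1,\dots,z_k]/\mathfrak a$, and lift these matrices to the polynomial ring. For a word of length $\ell$, the product of the lifted matrices has entries of degree $O(\ell)$, with coefficients of $O(\ell)$ bits. Since $k$ is fixed, this product can be computed in polynomial time. After subtracting the identity matrix, we must test whether each entry lies in $\mathfrak a$.

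Fix a strong Gröbner basis of $\mathfrak a$ for a degree-compatible monomial order [AL, §4.5]. This is a finite subset of $\mathfrak a$ such that the leading term of every nonzero element of $\mathfrak a$ is divisible by the leading term of one of its members.

To test a polynomial, repeatedly cancel its leading term using this basis. The polynomial lies in $\mathfrak a$ exactly when the process ends at zero. The leading monomial decreases at each step, so there are $O(\ell^k)$ steps. Each step multiplies the largest absolute value of a coefficient by at most a fixed constant. The test therefore takes polynomial time. This proves (3). ∎
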